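# Equivariant stability of Alexandrov spaces when the orbit spaces collapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Perelman's stability theorem equivariantly, with no restriction on the groups. If compact Alexandrov spaces $X_i$ converge to $X$ without collapse, then for large $i$ some homeomorphism $X_i\to X$ conjugates $\operatorname{Isom}X_i$ into $\operatorname{Isom}X$. Hence, under bounds on dimension, curvature, diameter and volume, all isometric actions are topologically restrictions of finitely many actions.

## 1. Results

Alexandrov spaces are compact, of dimension $n\ge1$ and curvature $\ge\kappa$. They may have boundary. Perelman proved that if $X_i\to X$ in this class, then $X_i$ is homeomorphic to $X$ for large $i$ [P1, K].

Suppose that $(X_i,G_i)\to(X,G)$ in the equivariant Gromov–Hausdorff topology, where $G_i$ and $G$ are closed groups of isometries. These are compact Lie groups [FY2]. The following is known.

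* **The groups.** For large $i$, the maps $G_i\to G$ in the equivariant approximations can be taken to be injective Lie homomorphisms $\varphi_i$. This is due to Mazur–Rong–Wang [MRW] and Harvey [H3, Theorem 3.1 and Proposition 4.1].
* **Non-collapsing orbit spaces.** Harvey proved that the actions are eventually topologically equivalent when the group is fixed and the actions are equicontinuous [H2]. This underlies his finiteness theorem for orbifolds [H1]. Alattar [A] weakened the hypothesis to $\dim G_i=\dim G$.
* **Collapsing orbit spaces.** There are equivariant stability results for spaces that are almost Euclidean at small scales, even under Ricci bounds. See Huang [Hu] for smooth limits and Wang [W] for a Reifenberg condition.

These results leave open the case $\dim G_i<\dim G$ with $X$ singular. The dimension jumps, for example, whenever the $G_i$ are finite with orders tending to infinity. We settle the general case.

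**Theorem A.** *Let $(X_i,G_i)\to(X,G)$, where all spaces are compact $n$-dimensional Alexandrov spaces of curvature $\ge\kappa$. Let $\theta_i:X_i\to X$ be the approximations accompanying $\varphi_i$. For large $i$ there are homeomorphisms $h_i:X_i\to X$ such that*
$$h_i(gx)=\varphi_i(g)h_i(x)\quad(g\in G_i),\qquad \sup_x d\big(h_i(x),\theta_i(x)\big)\to0 .$$

Let $\mathcal A$ be the class of $n$-dimensional Alexandrov spaces with curvature $\ge\kappa$, diameter $\le D$ and volume $\ge v>0$.

**Corollary B.** *There are finitely many $X^1,\dots,X^N\in\mathcal A$ such that every $Y\in\mathcal A$ admits a homeomorphism $h$ onto some $X^j$ with $h(\operatorname{Isom}Y)h^{-1}\subset\operatorname{Isom}X^j$.*

**Corollary C.** *There is $N=N(n,\kappa,D,v)$ with the following property. Every finite group $\Gamma$ of isometries of a space $Y\in\mathcal A$ normalizes a torus $T\subset\operatorname{Homeo}Y$, possibly trivial, with $[\Gamma:\Gamma\cap T]\le N$.*

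Theorem A also identifies the collapse $X_i/G_i\to X/G$, up to homeomorphism, with the orbit map $X/\varphi_i(G_i)\to X/G$.

**Method.** As in [H1], we cover the limit by cone-like sets that persist along the sequence, and transport the symmetry through them. Harvey builds the homeomorphisms between orbit spaces and lifts them. Our orbit spaces may have different dimensions, so we use cone-like sets in slices to the $G$-orbits. Different slices are incompatible. We therefore solve the problem for a whole family of choices at once, and then remove the parameter.

The topology adapts Edwards's wrapping construction and the torus and Alexander tricks [EK, S]. The Morse theory adapts Perelman's [P2] and Petrunin's tight maps [Pe]. The stacking argument in Section 6 is in the spirit of Gromov's microflexibility [G]. We use basic Alexandrov geometry [BGP, AKP] and the slice and Peter–Weyl theorems [B] freely.

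**Conventions.** Identify $G_i$ with $\varphi_i(G_i)$. Realize the convergence in a compact metric space $\mathcal X=X\sqcup\bigsqcup X_i$. Then $g_i\to g$ and $x_i\to x$ imply $g_ix_i\to gx$. Auxiliary spaces are locally compact, separable and metrizable.

For large $i$, the Lie algebra $\mathfrak g_i$ is an ideal of $\mathfrak g$. Indeed, $G_i\to G$ in the Hausdorff sense. So in any finite-dimensional orthogonal representation, $G_i$ and $G$ eventually fix the same vectors. Apply this to the orthogonal projection onto $\mathfrak g_i$, viewed in $\operatorname{End}\mathfrak g$.

## 2. Extending homeomorphisms across cones

In this section $G_i$ are arbitrary closed subgroups of a compact Lie group $G$. Let $Y$ be a $G$-space, contained as a closed subset in a space $\hat Y$. Subsets of $Y$ are taken to be $G$-invariant.

A *sequence over $Y$* is a sequence of $G_i$-spaces $E_i$ with continuous maps $p_i:E_i\to\hat Y$. Write $x_i\to y$ if $p_i(x_i)\to y$, where $i$ may run through a subsequence. We require that all such limits lie in $Y$, and that $g_ix_i\to gy$ whenever $G_i\ni g_i\to g$.

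Let $E_i,E_i'$ be two such sequences and let $O\subset Y$ be open. An **identification over $O$** is a sequence of $G_i$-homeomorphisms $h_i$, between invariant open subsets of $E_i$ and $E_i'$, with this property:

> If $x_i\to y\in O$, then $h_i(x_i)$ is eventually defined and tends to $y$. The same holds for $h_i^{-1}$.

Two identifications *agree over $O$* if they are eventually equal along all such sequences. *Preserving* a projection to a common space is defined in the same way. An *extension* of $h$ is an identification over a larger set that agrees with $h$ over $O$. "Near $C$" means over a neighborhood of $C$.

By compactness these conditions hold uniformly, for large $i$, over any compact $N\subset\hat Y$ with $N\cap Y\subset O$. After restricting the $h_i$, a preserved projection is preserved exactly.

**Lemma 2.1.**

(a) *Identifications $h^m$ over increasing open sets $O_m$ yield one over $\bigcup O_m$. Agreement with given identifications, and preservation of projections, pass to increasing unions.*

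(b) *Identifications over $O_1$ and $O_2$ that agree over $O_1\cap O_2$ have a common extension over $O_1\cup O_2$.*

*Proof.* For (a), exhaust by compact sets and take $h_i=h_i^{m(i)}$, with $m(i)\to\infty$ slowly enough.

For (b), by (a) it suffices to treat relatively compact open sets $O_l'\Subset O_l$. Restrict each map to the $G_i$-saturation of the preimage of a small neighborhood of $\overline{O_l'}$ in $\hat Y$. For large $i$ the restrictions coincide on the overlap. Their union is eventually injective, since two sequences with equal images have a common subsequential limit, near which one of the maps applies to both. ∎

**Lemma 2.2 (wrapping).** *Let $h$ identify $M_i\times\mathbb R^m$ with $M_i'\times\mathbb R^m$ near $C\times0\subset Y\times\mathbb R^m$, with $C$ compact. Then there is an identification $\tilde h$ near $C\times\mathbb R^m$, periodic under a lattice independent of $i$, that agrees with $h$ near $C\times0$. It preserves every projection of $M_i,M_i'$ that $h$ preserves. Over any part of $Y$, or fiber of such a projection, where $h$ is the identity, so is $\tilde h$.*

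*Proof.* Let $m=1$, and rescale so that $h$ is defined over $O\times(-2,2)$ with $O\supset C$. Let $T(r)=r+1$. Let $\omega$ be a homeomorphism of $\mathbb R$ equal to $T$ for $r\le-2/3$ and to the identity for $r\ge2/3$. Over $O\times(-1,2)$ consider
$$h\circ(\omega h^{-1}\omega^{-1})\circ(ThT^{-1}).$$
This agrees with $h$ for $r<1/3$ and with $ThT^{-1}$ for $r>2/3$. Its restriction to $(-1/3,4/3)$ therefore glues to an identification over $O\times\mathbb R/\mathbb Z$.

For general $m$, do this in each coordinate in turn. The result moves the torus coordinate by amounts tending to zero, so it lifts to the required $\tilde h$. The remaining assertions follow from the formula. ∎

For a proper map $L\to P$, with $L$ possibly empty, let $cL=P\sqcup(L\times(0,\infty))$ be the open mapping cylinder. Put $Q=\mathbb R^k\times[0,\infty)$. The natural map $\mathbb R^k\times cL\to P\times Q$ is proper and is bijective over $P\times\partial Q$. The part over $P\times\partial Q$ is the *core*. Every homeomorphism of $Q$ lifts canonically to $\mathbb R^k\times cL$.

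**Lemma 2.3.** *Let $P_i$ be a sequence over $P$, and let $L_i,L_i'\to P_i$ be proper $G_i$-maps. Let $h$ identify $\mathbb R^k\times cL_i$ with $\mathbb R^k\times cL_i'$ over an open set $O\supset P\times\operatorname{int}Q$, preserving $P_i$. Then $h$ extends over $P\times Q$, preserving $P_i$.*

*Proof.* Let $\sigma\subset\mathbb R^k$ be a $j$-dimensional cube. Put
$$D=\sigma\times[0,\delta],\qquad \partial_+D=(\partial\sigma\times[0,\delta])\cup(\sigma\times\{\delta\}).$$

*Claim.* Let $A\subset C\subset P$ be compact. Given $h$ near $(C\times\partial_+D)\cup(A\times D)$, there is an identification near $C\times D$ that agrees with $h$ near that set.

Put $m=k-j$ and write points of $Q$ as $(u,z)$, with $u\in\mathbb R^m$ and $z\in\mathbb R^j\times[0,\infty)$. After a homeomorphism of $Q$, we have $D=\{u=0,\ |z|\le1\}$, and $\partial_+D$ is a closed hemisphere.

Identify the half-space of pairs $(u,|z|)$ with the radial compactification of $\mathbb R^{m+1}$ minus one boundary point, sending $(0,1)$ to $0$. Then $\{z\ne0\}=\partial_+D\times\mathbb R^{m+1}$. Wrap $h$ in these $m+1$ directions. The resulting homeomorphisms preserve $P_i$ and have uniformly small displacement. So they extend by the identity across $z=0$. We obtain an identification $h'$ near $C\times Q$ that agrees with $h$ near $C\times\partial_+D$.

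Now $g=h'^{-1}h$ is defined near $A\times D$ and is the identity near $A\times\partial_+D$. Wrap it in the $u$-directions and extend it by the identity on $|z|\ge1$. This gives $\tilde g$ over $N\times Q$, for a neighborhood $N$ of $A$, with uniformly small displacement.

Choose invariant continuous functions $\beta_i:P_i\to[0,1]$, equal to $1$ near $A$ and supported where $\tilde g_i$ is defined. Conjugate $\tilde g_i$ by the dilation of $Q$ with factor $\beta_i$, and use the identity where $\beta_i=0$. The result $g'$ is continuous, because its support lies in $|z|\le\beta_i$ and its displacement is multiplied by $\beta_i$. Then $h'g'$ proves the claim.

By Lemma 2.1(a), it remains to construct an identification near $C\times I\times[0,R]$, with $C$ compact and $I$ a large cube, that agrees with $h$ near a given compact subset $C_0$ lying in $O$.

Subdivide $I$ finely and take $\delta$ small. For a cell $\sigma$, let $A_\sigma$ be the union, over the top cells $\tau\supset\sigma$, of the projections to $C$ of $C_0\cap(C\times\tau\times[0,\delta])$. The sets $A_\sigma\times\sigma\times[0,\delta]$ and $C\times I\times[\delta,R]$ lie in $O$ and cover $C_0$. Keep $h$ near them. Apply the claim to the cells in order of increasing dimension, gluing by Lemma 2.1(b). ∎

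A **chart** for $E_i,E_i'$ consists of the following data:

* an open set $U\subset Y$ and a proper $G$-map $q:U\to P\times Q$ that is bijective over $P\times\partial Q$, with core $U^0=q^{-1}(P\times\partial Q)$;
* invariant open sets $U_i\cong\mathbb R^k\times cL_i$ in $E_i$ and $U_i'\cong\mathbb R^k\times cL_i'$ in $E_i'$, with natural maps $q_i$ to the same $P_i\times Q$.

On both sides we require two things. If $x_i\to y\in U$, then $q_i(x_i)$ is eventually defined and tends to $q(y)$. If $q_i(x_i)$ converges, then $x_i$ subconverges in $U$.

**Corollary 2.4.** *If $U\setminus U^0\subset O$, then an identification over $O$ that preserves $P_i$ over $O\cap U$ extends over $O\cup U$, preserving $P_i$ over $U$.*

*Proof.* It is an identification over the open set $q(O\cap U)$, so Lemma 2.3 extends it. Over $O\cap U$ the extension agrees with the given identification. At points of $U^0$ it has the right limits because $q$ is injective over $P\times\partial Q$. Now glue. ∎

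No uniformity in $i$ is required of the product structures on $U_i$ and $U_i'$. This is what allows the groups to vary.

## 3. Tight systems

Let a compact Lie group $K$ act isometrically on an Alexandrov space $Z$. Write $\log_xa\in T_xZ$ for any vector of length $|xa|$ tangent to a shortest path from $x$ to $a$. For fixed $x$ it is unique for almost every $a$, and it is continuous in $a$ at such points.

An *admissible function* is a formal finite sum
$$u=c+\sum_j\int\phi_j\big(\tfrac12|\cdot\,a|^2\big)\,d\mu_j(a),$$
with $\phi_j$ smooth and nondecreasing and $\mu_j$ finite positive measures. It is Lipschitz and semiconcave. In a continuous family, the $\phi_j$ are locally fixed, while $c$ and the $\mu_j$ vary continuously, the latter weakly. Define
$$D_xu=\sum_j\phi_j'\big(\tfrac12|x\,\cdot|^2\big)\mu_j,\qquad \mathsf k_x(a,a')=\max\langle\log_xa,\log_xa'\rangle,$$
$$[u,u']_x=\iint\mathsf k_x\;dD_xu\;dD_xu'.$$

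The first variation formula reads $d_xu(v)=-\int\max\langle v,\log_xa\rangle\,dD_xu(a)$. Together with $du\le\langle\nabla u,\cdot\rangle$, it gives
$$du'(\nabla u)\le-\int du(\log_xa')\,dD_xu'(a')\le[u,u']_x.\tag{1}$$
Semiconcavity of squared distances and Taylor's formula give
$$\int\mathsf k_x(a,y)\,dD_xu(a)\le u(x)-u(y)+O(|xy|^2).\tag{2}$$

**Lifting.** Choose probability measures $\pi_i^a$ on $X_i$, continuous and $G_i$-equivariant in $a\in X$, and supported within $o(1)$ of $a$. They are obtained from a partition of unity by averaging over $G_i$. Replacing $\mu_j$ by $\int\pi_i^a\,d\mu_j(a)$ lifts admissible functions from $X$ to $X_i$, affinely and equivariantly.

Each admissible function on $X$ thus becomes a continuous function on $\mathcal X$. Angles are lower semicontinuous, so $[u,u']_x$ is upper semicontinuous in $x\in\mathcal X$ and in parameters.

A *system* $\Delta$ of dimension $d$ is an affine family $\Psi_\ell$ of admissible functions, indexed by a $d$-dimensional compact convex set. Its *locus* is the set of $x$ for which $\Psi_\ell(x)$ is independent of $\ell$. Put $w=\min_\ell\Psi_\ell$.

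The system is **tight at $x$** if for every $\ell$ in the relative boundary there is $\ell'$ with $[\Psi_\ell,\Psi_{\ell'}]_x<0$. Tightness is an open condition in $x$ and in parameters, also on $\mathcal X$.

**Lemma 3.1.** *If $\Delta$ is tight at $x$, then $d\le n$. If moreover $x$ is not in the locus, then $d_xw>0$ in some direction.*

*Proof.* Put $\psi_\ell=d_x\Psi_\ell$. The gradient $v_\ell=\nabla_x\Psi_\ell$ is the unique maximizer of $\psi_\ell(v)-\frac12|v|^2$, and $\psi_\ell(v_\ell)=|v_\ell|^2$. By (1) and compactness, there is $\eta>0$ such that every boundary point $\ell$ has an $\ell'$ with $\psi_{\ell'}(v_\ell)\le-\eta$.

Let $c$ be an affine function of $\ell$. Suppose $\ell$ minimizes $\max_v(\psi_\ell(v)-\frac12|v|^2)-c(\ell)$ on a compact convex subset. Differentiating toward any $\ell'$ in that subset gives
$$\psi_{\ell'}(v_\ell)-c(\ell')\ge|v_\ell|^2-c(\ell).\tag{3}$$

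Take the whole index set, and $c$ of oscillation less than $\eta$. Then $\ell$ is interior, so the affine function $\ell'\mapsto\psi_{\ell'}(v_\ell)-c(\ell')$ is constant. Hence the Lipschitz map $v\mapsto\psi_\bullet(v)$, from $T_xZ$ to affine functions modulo constants, covers a neighborhood of $0$. Thus $d\le n$.

If $x$ is not in the locus, the minimizers of $\Psi_\ell(x)$ form a proper face. Apply (3) to that face with $c=0$. We get $d_xw(v_\ell)\ge|v_\ell|^2$, and $v_\ell\ne0$ because $\ell$ is a boundary point. ∎

The next observation is where non-collapsing enters.

**Lemma 3.2.** *Let $x_j\in Z_j$ converge to $p\in Z$, where all spaces have dimension $n$. For $a$ in a countable dense subset of $Z$, choose $a_j\to a$. Pass to a subsequence so that $T_{x_j}Z_j\to T$ and $\log_{x_j}a_j\to\iota(a)$. If $v\in T$ lies on a line through the vertex and $\langle v,\iota(a)\rangle=0$ for all $a$, then $v=0$.*

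*Proof.* Hinge comparison gives $|aa'|\le\mathrm{const}\cdot|\iota(a)\,\iota(a')|$. So the closure of the image of $\iota$ has Hausdorff dimension at least $n$. If $v\neq0$, the splitting theorem shows that $v^\perp$ has dimension at most $n-1$. ∎

**Lemma 3.3 (after Perelman).** *Given $p\in Z$ and $\epsilon,A>0$, there is a $K_p$-invariant admissible $u$ such that $D_pu$ has mass less than $\epsilon$ and $u''\le-A$ along unit-speed geodesics near $p$. For $(Z,K)=(X,G)$, the lift of $gu$ has this concavity near $gp$, uniformly for $g\in G$ and large $i$.*

*Proof.* There are $a^1,\dots,a^N$ and $c>0$ such that
$$\max_l|\langle v,\log_x\tilde a^l\rangle|\ge c$$
whenever $x$ is near $p$, each $\tilde a^l$ is near $a^l$, and $v$ is a unit tangent to a geodesic passing through $x$. Otherwise, longer and longer initial segments of a dense sequence would contradict Lemma 3.2. The same argument covers points of $X_i$ near $gp$ and $ga^l$.

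Take $u=\sum_l\phi_l(\frac12|\cdot\,a^l|^2)$, where at $\frac12|pa^l|^2$ the derivative $\phi_l'$ is small and positive and $\phi_l''$ is very negative. The chain rule gives the concavity. It survives averaging over $K_p$ and over the measures $\pi_i^a$. ∎

A *base* is a $K$-space $B$ on which $\dim K_b$ is locally constant. The identity component of $K_b$ then acts trivially on a small slice at $b$. A $G$-space locally of the form $\Lambda\times G/H$, with trivial action on $\Lambda$, is a base for $G$. It is also a base for $G_i$, because $\mathfrak g_i$ is an ideal.

A **tight family** $S\to B$ of codimension $d$ is an invariant set $S\subset B\times Z$ with the following property. Near each of its orbits, $S$ is the locus of a continuous equivariant family of $d$-dimensional systems $\Delta_b$ that is tight along that orbit. Equivariance is understood up to affine reindexing. For example, $B\times Z$ is a tight family of codimension $0$.

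A *lifted* tight family is a subset of $B\times\mathcal X$ whose part $S$ in $B\times X$ is $G$-invariant, and which is described near each orbit of $S$ by such systems and their lifts.

## 4. Slices

Let $\mathcal F$ be the space of continuous functions on $Z$ whose $K$-translates span a finite-dimensional space. It is dense in $C(Z)$. For $\rho\in C(Z)$ put
$$u_\rho(x)=\tfrac12\int|xa|^2\rho(a)\,da,$$
using Hausdorff measure. If $\rho\in\mathcal F$, then $u_\rho(gx)$ is smooth in $g$.

**Lemma 4.1.** *For $\xi\in\mathfrak k$, the curve $\exp(t\xi)x$ has a velocity $\xi(x)$ in the Euclidean factor of $T_xZ$. The map $\xi\mapsto\xi(x)$ is linear with kernel $\mathfrak k_x$. The function $|\xi(x)|$ is continuous. If $\log_pa$ is unique, then $\langle\xi(x),\log_xa\rangle$ is continuous at $x=p$.*

*Proof.* By concentrating $\rho$, we see that each function $\langle e,\cdot\rangle$ on $T_xZ$ is a locally uniform limit of functions $-d_xu_\rho$ with $0\le\rho\in\mathcal F$.

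Put $v_t=t^{-1}\log_x(\exp(t\xi)x)$. As $t\downarrow0$, the difference quotient of $u_\rho$ equals $d_xu_\rho(v_t)+o(|v_t|)$ and has a limit linear in $\xi$. Hence $v_t$ is bounded and has a unique limit $\xi(x)$, and $\langle e,\xi(x)\rangle$ is linear in $\xi$ for every $e$. In particular $\xi(x)$ and $(-\xi)(x)$ are opposite. An orbit of speed zero is constant. This proves the first two assertions.

Differentiate $d(a,\exp(t\xi)x)=d(\exp(-t\xi)a,x)$ from both sides of $t=0$. This shows that $\langle\xi(x),\log_xa\rangle$ and $-\langle\xi(a),\log_ax\rangle$ have the same maximum and minimum over choices of geodesics. The last assertion follows.

Now let $x_j\to p$, and use Lemma 3.2 with fixed points $a$ for which $\log_pa$ is unique. The vectors $\xi(x_j)$ are bounded, since otherwise their normalizations would contradict that lemma. Any limit $v$ satisfies $\langle v,\iota(a)\rangle=\langle\xi(p),\log_pa\rangle$. If $\xi(p)=0$, then $v=0$.

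Otherwise write $\xi(p)=ce$ with $|e|=1$. The correspondence $\log_pa\mapsto\iota(a)$ does not decrease angles. Approximating $\pm e$, we get opposite unit vectors $\pm e'\in T$ with
$$\angle(\pm e',\iota(a))\ge\angle(\pm e,\log_pa).$$
Both pairs of angles sum to $\pi$, so equality holds. Lemma 3.2 now gives $v=ce'$. Thus $|v|=|\xi(p)|$. ∎

Let $\mathsf T_x=\{\xi(x):\xi\in\mathfrak k\}$. Let $\operatorname{ver}_x(a)$ be the component of $\log_xa$ in $\mathsf T_x$, and let $\operatorname{hor}_x(a)$ be the length of the other component. Put
$$\operatorname{ver}_x\rho=\int\rho\operatorname{ver}_x,\qquad \eta_x(\rho)=\int\rho\operatorname{hor}_x .$$
For $\rho,\rho'\ge0$ we have
$$[u_\rho,u_{\rho'}]_x\le\langle\operatorname{ver}_x\rho,\operatorname{ver}_x\rho'\rangle+\eta_x(\rho)\eta_x(\rho').\tag{4}$$

On linear maps $\sigma:\mathsf T_x\to\mathcal F$, define the seminorm $\|\sigma\|=\eta_x\big(\sup_{|e|\le1}\sigma(e)\big)$.

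Suppose $\operatorname{ver}_x$ is injective on a subspace $W\subset\mathcal F$. Let $\sigma_W$ be orthogonal projection onto $\operatorname{ver}_xW$, followed by $(\operatorname{ver}_x|_W)^{-1}$. The **slope** of $W$ at $x$ is
$$\|\sigma_W\|=\eta_x(\nu_W),\qquad \nu_W=\sup\{\rho\in W:|\operatorname{ver}_x\rho|\le1\}.$$
If $\operatorname{ver}_x|_W$ is not injective, the slope is infinite. Call $W$ *complete at $x$* if it is $K_x$-invariant and $\operatorname{ver}_x:W\to\mathsf T_x$ is an isomorphism.

**Lemma 4.2.**

(a) *Every $e\in\mathsf T_x$ equals $\operatorname{ver}_x\rho$ for some $0\le\rho\in\mathcal F$ with $\eta_x(\rho)$ arbitrarily small.*

(b) *There are complete subspaces of arbitrarily small slope.*

(c) *The slope is upper semicontinuous in $(x,W)$, as $W$ varies within a finite-dimensional space.*

*Proof.* (a) Approximate the vectors $\pm e_l$ of an orthonormal basis using concentrated functions, and take positive combinations.

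(b) By (a), $\operatorname{ver}_x$ has a right inverse of small seminorm. Average it over $K_x$ and take the image.

(c) The length of a vertical component is the supremum of its pairings with $\xi(x)$ over $|\xi(x)|<1$. By Lemma 4.1, $|\operatorname{ver}_x\rho|$ is lower semicontinuous. Likewise $\operatorname{hor}_x(a)$ is upper semicontinuous at any given $x$, for almost every $a$. Apply Fatou's lemma. ∎

Let $W$ be complete at $x$, of slope less than $\epsilon\le1$. By (a), there is a $K_x$-invariant $\nu\ge\nu_W$ with $\operatorname{ver}_x\nu=0$ and $\eta_x(\nu)<\epsilon$. Define the system
$$\Delta^W=\{u_{\nu+\rho}-u_\rho(x):\rho\in W,\ |\operatorname{ver}_x\rho|\le1\}.$$
It is tight at $x$, because for $|\operatorname{ver}_x\rho|=1$ inequality (4) gives
$$[u_{\nu+\rho},u_{\nu-\rho}]_x<-1+\epsilon^2.\tag{5}$$

**Lemma 4.3.** *Let $B$ be locally of the form $\Lambda\times K/H$, and let $c:B\to Z$ be a $K$-map that is injective on orbits. Let $W_b$ be a continuous equivariant field of subspaces, locally contained in a finite-dimensional space. Assume $W_b$ is complete and of slope less than $1$ at $c(b)$. Then near any compact part of the graph of $c$, the equations*
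$$u_\rho(z)=u_\rho(c(b))\qquad(\rho\in W_b)\tag{6}$$
*define a tight family. They determine $b=R(\lambda,z)$ continuously and equivariantly from $z$ and $\lambda=Kb$, on an open subset of $B/K\times Z$. For $(Z,K)=(X,G)$ they define a lifted tight family, and $R$ extends to an open subset of $B/G\times\mathcal X$.*

*Proof.* The equations describe the locus of $\Delta^{W_b}$. Choose $\nu-\nu_W$ at one point of $B$ and extend it equivariantly, constant in $\lambda$. Tightness follows from (5) and openness.

The point $z$ enters (6) only through finitely many continuous functions $u_\rho(z)$. At $z=c(b)$, the derivative of the equations along the orbit of $b$ is the nondegenerate pairing $\langle\xi(z),\operatorname{ver}_z\rho\rangle$. Apply the implicit function theorem with continuous parameters. ∎

## 5. Cone-like neighborhoods

Let $S\to B$ be a tight family, given near $s=(b,p)$ by systems $\Delta_{b'}$. We use three operations. Each restricts $S$ to a small invariant neighborhood of $s$ and presents that neighborhood as a tight family. Data invariant under a stabilizer are extended equivariantly using a slice.

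**(F) Framing.** Suppose $d_pw_b>0$ in some direction. Then $(b',x)\mapsto(b',w_{b'}(x))$ presents $S$ near $s$ as a tight family over $B\times\mathbb R$, of codimension $d+1$.

To see this, choose $y$ with $\delta=|py|$ small and $w_b(y)\ge w_b(p)+c\delta$, where $c>0$ is independent of $\delta$. Put
$$u=\int_{K_b}\phi\big(\tfrac12d(\cdot,gy)^2\big)\,dg,$$
where $\phi'(\delta^2/2)>0$ and $\phi'=0$ beyond $2\delta^2$. Every $\Psi\in\Delta_b$ satisfies $\Psi(gy)\ge\Psi(p)+c\delta$. So (2) gives $[u,\Psi]_p<0$.

Choose $M$ so large that $[u,u+M\Psi]_p<0$ for all $\Psi\in\Delta_b$. The system
$$\{u+t(\Psi-v):\Psi\in\Delta_{b'},\ 0\le t\le M\}$$
is indexed by a truncated cone. Its locus is the level $w_{b'}=v$ in the old locus. It is tight at $p$:

* the base $t=M$ pairs negatively with the apex $t=0$;
* a lateral point $u+t\Psi$ pairs negatively with $u+M\Psi'$, where $[\Psi,\Psi']_p<0$.

**(S) Slicing.** Put $J=K_s$, let $B'$ be a slice at $b$, and put $P=K\times_JB'$. For the action of $K_b$, choose $W$ complete at $p$ of slope less than $\epsilon$. Lemma 4.3 gives a $K_b$-map from a neighborhood of $K_bp$ to $K_b/J$. Since $K_b/J\times B'=K_b\times_JB'$, this lifts $S\to B$ near $s$ to a map $S\to P$.

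The fiber over $[e,b']$ is the locus of $\Delta_{b'}+A\Delta^W$, indexed by the product of the index sets. We check tightness. Each $\Psi\in\Delta_b$ is constant on $K_bp$, so $d_p\Psi$ vanishes on the tangent space of that orbit. The first variation formula then gives $[\Psi,u_{\nu+\rho}]_p\le c_0\epsilon$, with $c_0$ depending only on $\Delta_b$.

If $\Psi$ is a boundary member, choose $\Psi'$ with $[\Psi,\Psi']_p\le-\eta$, where $\eta>0$ is uniform. Then
$$[\Psi+Au_{\nu+\rho},\Psi'+Au_\nu]_p\le-\eta+2c_0A\epsilon+2A^2\epsilon^2 .$$
If $|\operatorname{ver}_p\rho|=1$, then (5) gives
$$[\Psi+Au_{\nu+\rho},\Psi+Au_{\nu-\rho}]_p\le[\Psi,\Psi]_p+2c_0A\epsilon-A^2(1-\epsilon^2).$$
Both bounds are negative if we first take $A$ large and then $\epsilon$ small. So $S\to P$ is tight, $P$ is a base, and $s$ has the same stabilizer as its image in $P$.

The map $P\to B$ has the following property.

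> **(O)** For nearby $\pi,\pi'\in P$ over the same $b'$, there is $\xi(\pi,\pi')\in\mathfrak k_{b'}$ with $\exp(\xi)\pi=\pi'$. The function $\xi$ is continuous, equivariant, and zero on the diagonal.

Indeed, for $b'\in B'$ we have $\mathfrak k_{b'}=\mathfrak k_b$, and we take the shortest such $\xi$ in an invariant inner product. Property (O) is preserved under composition. When $B$ has a Euclidean factor with trivial action, we use product slices, so that $P$ retains an open subset of that factor.

**(C) Making the system concave.** Suppose $K_s=K_b$. Add the function of Lemma 3.3 to every member of the system. The locus is unchanged and tightness persists. All members now satisfy $\Psi''\le-1$ near $p$.

A *refinement* is the result of finitely many operations, possibly performed at different points. It presents an open subset of $S$ as a tight family over some $P\times\mathbb R^k$, where $P\to B$ has property (O). The **rank** of $s$ is the largest codimension of a refinement containing $s$. It is at most $n$ by Lemma 3.1, and the sets $\{\text{rank}\ge d\}$ are open.

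**Proposition 5.1.**

(a) *In a tight family $S\to B$, every point $s$ has arbitrarily small invariant neighborhoods $U\cong\mathbb R^k\times cL$, equivariantly over $B$. Here $L\to P$ is proper and $P\to B$ comes from a refinement. The point $s$ lies in the core, and all points off the core have larger rank than $s$.*

(b) *Let $S\to B\times\mathbb R^m$ be tight, let $S_0$ be its part over $B\times\{v_0\}$, and let $N_j$ be the ball of radius $1/j$ about $v_0$. Regard $S_0\times N_j$ and $S|_{B\times N_j}$ as sequences of $K$-spaces over $S_0\subset S$. Every identification between them over an invariant open subset of $S_0$, preserving $B\times\mathbb R^m$, extends to such an identification over $S_0$.*

(c) *If $S\to B\times\mathbb R^m$ is tight and proper, then over every relatively compact invariant open subset of $B$ it is equivariantly a product with $\mathbb R^m$.*

*Proof.* We use descending induction on the codimension. Above $n$, the family is empty.

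(a) Take a refinement realizing the rank of $s$, and apply (S) and (C) at $s$. By maximality, (F) is not applicable. Hence $d_pw\le0$, and by strict concavity $p$ is a strict local maximum of $w$.

Choose a small ball about $p$, and translate it along the orbit. For $(\pi,v)$ in a small invariant neighborhood of the image of $s$, the function $w_{\pi,v}$ has a unique maximum in the corresponding ball. This maximum is interior and depends continuously on $(\pi,v)$. It lies in the locus by Lemma 3.1.

Put $r=\max w_{\pi,v}-w_{\pi,v}$. Shrink $P$, and choose a small open box $I\subset\mathbb R^k$ and a small $\epsilon$. Then the part $U$ of the locus in these balls with $v\in I$ and $r<\epsilon$ is proper over $P\times I\times[0,\epsilon)$. This map is bijective over $r=0$.

Where $r>0$, the function $w$ has positive derivative toward its maximum. By (F), this part of $U$ is a tight family over $P\times I\times(0,\epsilon)$, of codimension exceeding the rank of $s$. By the inductive hypothesis (c), after shrinking $P$ it is $L\times I\times(0,\epsilon)$. Properness extends this product structure to a homeomorphism $U\cong\mathbb R^k\times cL$.

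(b) Let $h$ be given over $O$. The neighborhoods in (a) provide charts for the two sequences, with $P_j$ of the form $P\times N_j$. Suppose such a chart satisfies $U\setminus U^0\subset O$, and let $\pi,\pi'$ be the two projections to $P_j$. Using (O), put
$$\gamma_j(x)=\exp\big(\beta_j(x)\,\xi(\pi x,\pi'h_jx)\big)\,x .$$
Here the $\beta_j$ are invariant cutoffs, equal to $1$ over sets that exhaust $O\cap U$ slowly enough that the exponents tend uniformly to zero.

The exponent is equivariant, so $\gamma_j$ is an equivariant homeomorphism. Its inverse is obtained by changing the sign of the exponent. Thus $\gamma$ is an identification over $U$ preserving $B\times\mathbb R^m$, and $h\gamma^{-1}$ preserves $P_j$ over $O\cap U$. Extend $h\gamma^{-1}$ over $U$ by Corollary 2.4, and compose with $\gamma$. This extends $h$ over $O\cup U$.

If $h$ is defined at all points of rank greater than $d$, this argument applies at every point of rank $d$. Countably many such steps and Lemma 2.1 extend $h$ over all points of rank $d$. Descending on $d$ proves (b).

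(c) Apply (b) with $O=\varnothing$. By properness, a term with large $j$ is a trivialization over $N_j$ and over any prescribed compact part of $B$. Patch these trivializations over increasing cubes, as in the usual proof that a bundle over $\mathbb R^m$ is trivial. ∎

**Proposition 5.2.** *Let $B$ be locally $\Lambda\times G/H$. Consider a lifted tight family with parts $S\subset B\times X$ and $S_i\subset B\times X_i$. Let $F\subset S$ be closed and invariant, with $G_s=G_b$ for every $s=(b,p)\in F$. Then every identification of $S$ with $S_i$ over $S\setminus F$ that preserves $B$ extends to such an identification over $S$.*

*Proof.* Operations (F) and (C) take lifted families to lifted families. Define rank using only these two operations. At $s\in F$, the proof of Proposition 5.1(a) does not need (S). It therefore gives a neighborhood $U$ with $P$ open in $B$.

For large $i$, the lifted systems are tight and strictly concave on the same balls, uniformly in the parameters. The lifted functions $w$ and their maximal values converge uniformly. So the same inequalities define open sets $U_i'\subset S_i$ that are proper over $P\times I\times[0,\epsilon)$ and bijective over $r=0$. They stay away from the boundaries of the balls, and hence are $G_i$-invariant.

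Apply (F) and Proposition 5.1(c) in $X_i$, with the group $G_i$. After one shrinking of $P$, independent of $i$, we get $U_i'\cong\mathbb R^k\times cL_i'$. This is a chart with $P_i=P$.

Every point of $U\setminus U^0$ has larger rank than $s$. Extend over $F$ by Corollary 2.4, descending on rank as before. ∎

## 6. Removing a parameter

Let $\Lambda$ be a parameter space with trivial action. We consider identifications of $\Lambda\times X$ with $\Lambda\times X_i$, over subsets of $\Lambda\times X\subset\Lambda\times\mathcal X$. They will always preserve $\Lambda$.

A **constraint** consists of data $(B_\alpha,c,W)$ as in Lemma 4.3, with $B_\alpha/G$ open in $\Lambda$, and an invariant open set $O_\alpha\subset\Lambda\times X$ in the domain of the resulting map $R_\alpha$. We require that
$$W_\alpha(\lambda,x):=W_{R_\alpha(\lambda,x)}$$
have slope less than $1$ at $x$, for all $(\lambda,x)\in O_\alpha$.

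A **problem** is an invariant open set $O\subset\Lambda\times X$ with a finite ordered list of constraints $O_\alpha\subset O$ that is *nested*. This means that for $\alpha<\alpha'$, at each point of $O_\alpha\cap O_{\alpha'}$:

* $W_\alpha\subset W_{\alpha'}$;
* on a neighborhood in $\Lambda\times\mathcal X$, the map $R_\alpha$ is constant on the fibers of $R_{\alpha'}$.

A **solution** is an identification over $O$ that preserves each $R_\alpha$ over $O_\alpha$. On an overlap, preserving a later constraint implies preserving the earlier one.

**Lemma 6.1.** *Fix a problem, compact invariant sets $C\subset O$ and $C_\alpha\subset C\cap O_\alpha$, and a continuous invariant map $\iota:X\to\mathbb R^e$. Add a dummy parameter $v\in\mathbb R^e$, and suppose the resulting problem has a solution near*
$$\Gamma=\{(\lambda,\iota(x),x):(\lambda,x)\in C\}.$$
*Then there is an identification near $C$ that preserves each $R_\alpha$ near $C_\alpha$.*

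*Proof.* **Step 1: reduction to collars.** For a point of $C$, let $\alpha$ be the largest index such that $C_\alpha$ contains it. If there is none, put $\alpha=0$, and let $R_0$ be the projection from $O_0=O$ to $B_0=\Lambda$.

Apply Proposition 5.1(a), with the group $G$, to $R_\alpha$. We get a small neighborhood $U\Subset O_\alpha$ whose closure misses $C_{\alpha'}$ for all $\alpha'>\alpha$. Here $P=\Lambda'\times G/J$, with $\Lambda'$ open in $\Lambda$.

Put the point over $0\in Q$, and let $\zeta$ be the logarithm of the norm on $Q$. Dilations identify $\{\zeta>-\infty\}\subset U$ with a product $L\times\mathbb R$, on which $R_\alpha$ is independent of $\zeta\in\mathbb R$. Set $\zeta=+\infty$ outside $U$.

Choose finitely many such $U_1,\dots,U_N$, centered at $(\lambda_l,x_l)$, with indices $\alpha_1\le\dots\le\alpha_N$. Choose them together with compactly supported cutoffs $\beta_l$ on $\Lambda_l'$ so that the sets $\{\beta_l>0,\ \zeta_l<0\}$ cover $C$. Define
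$$I_l(\lambda,x)=\begin{cases}\{\beta_l(\lambda)\}&\zeta_l<0,\\ [0,\beta_l(\lambda)]&\zeta_l=0,\\ \{0\}&\zeta_l>0.\end{cases}$$
The sets
$$C^l=\{(\lambda,\tau_1,\dots,\tau_l,x):(\lambda,x)\in C,\ \tau_j\in I_j(\lambda,x)\}$$
are compact, and $C^0=C$.

On $C^N$ the point $v=\sum\tau_j\iota(x_j)/\sum\tau_j$ is defined. It is close to $\iota(x)$ if the $U_l$ are small. Substituting it in the given solution yields a solution near $C^N$.

We now eliminate $\tau_N,\dots,\tau_1$ in turn. At stage $l$ we have an identification near $C^l$. It preserves $R_\alpha$ over $O_\alpha$ for $\alpha\le\alpha_l$, and near $C_\alpha$ for every $\alpha$. The construction below changes it only over $U_l$ and preserves $R_{\alpha_l}$ there. By nesting and our ordering, these properties persist.

Absorb $\tau_1,\dots,\tau_{l-1}$ into the parameters, and drop the index $l$ from $\beta$ and $\zeta$. Let $h_t$ be obtained by setting $\tau_l=t\beta(\lambda)$, for $0\le t\le1$. Choose a compactly supported cutoff $\chi$ on $\Lambda'$ equal to $1$ on $\operatorname{supp}\beta$, and a compact neighborhood $\Lambda^*\subset\Lambda'$ of $\operatorname{supp}\chi$.

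The family $\psi_t=h_0^{-1}h_t$ is defined near the part of $C^{l-1}$ where $\zeta=0$. After rescaling $\zeta$, there are compact invariant sets $A_1,A_2,A_3\subset L$, each in the interior of the next, such that:

* $\psi$ is an identification near $A_3\times[-2,2]\times[0,1]$;
* $A_1\times[-2,2]$ contains the part of $C^{l-1}$ with $\lambda\in\Lambda^*$ and $|\zeta|\le2$.

**Step 2: interpolation.** We construct an identification $g$ near $A_1\times[0,1]$ that preserves $R_{\alpha_l}$. It will agree with $\psi_1$ near $\zeta=0$, and be the identity near $\zeta=1$ and where $\chi=0$.

Wrap $\psi$ in the $\zeta$-direction. For large $i$ this gives a continuous family $\tilde\psi_t$ of $G_i$-equivariant open embeddings, of period $1$, equal to $\psi_t$ for $|\zeta|\le1/4$. These maps and their inverses are defined on $A_3\times\mathbb R$ and move points by at most $\epsilon_i\to0$. They are the identity if $t=0$ or $\beta=0$. Extend the family constantly for $t\notin[0,1]$.

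Now **fix $i$**, and fix $t_*\in[0,1]$. Consider $\tilde\psi_{t_*}^{-1}\tilde\psi_t$ on $\zeta<1/3$ and the identity on $\zeta>2/3$, for $|t-t_*|<1/j$. As a sequence in $j$, this defines an identification. Apply Proposition 5.1(b), with group $G_i$, to the tight family
$$(\operatorname{int}A_3\times\mathbb R)\times\mathbb R_t\longrightarrow B_{\alpha_l}\times\mathbb R_t .$$
It gives an extension $\kappa_t$. Replace $\kappa_t$ by $\kappa_t\kappa_{t_*}^{-1}$, and then replace $t$ by $t_*+\chi(\lambda)(t-t_*)$. The values at both ends are unchanged, and now $\kappa_t$ is the identity where $\chi=0$.

Take $j$ large. For $t$ near $t_*$, the map $\tilde\psi_{t_*}\kappa_t$ and its inverse are defined on $A_2\times[-1,2]$ and move points by at most $\epsilon_i+1/i$. The map equals $\tilde\psi_t$ for $\zeta\le1/4$ and $\tilde\psi_{t_*}$ for $\zeta\ge3/4$. Call it a *block* from $t$ to $t_*$. Exchanging the two ends in the construction gives blocks from $t_*$ to $t$.

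Since $[0,1]$ is connected, some finite chain of blocks leads from $1$ to $0$. Let $m_i$ be its length. Translate the blocks to consecutive unit intervals. By periodicity they agree within $1/4$ of each junction. Their displacement is small, so together they form an open embedding of
$$\operatorname{int}A_2\times(-1/4,\ m_i+1/4).$$

Conjugate this embedding by a $1$-Lipschitz homeomorphism of the $\zeta$-line that is the identity for $\zeta\le1/4$ and translation by $1-m_i$ for $\zeta\ge m_i-1/4$. The resulting map $g_i$ and its inverse still move points by at most $\epsilon_i+1/i$, however large $m_i$ is. Thus $g=(g_i)$ is the required identification.

**Step 3: gluing.** For $\lambda\in\Lambda^*$, use $h_1$ where $\zeta\le0$ and $h_0g$ where $0\le\zeta\le1$. Use $h_0$ on the closure of the rest of $C^{l-1}$. These agree near the intersections of the three pieces. Lemma 2.1 gives an identification near $C^{l-1}$. ∎

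## 7. Proofs of the main results

**Theorem 7.1.** *Every problem has a solution.*

*Proof.* The *type* of $x\in X$ is the pair $(\dim G_x,\#\pi_0G_x)$, ordered lexicographically. Types are well ordered. By the slice theorem, a point near $x$ has either smaller type or a stabilizer conjugate to $G_x$.

We prove by induction on $\tau$ that every problem whose points have type at most $\tau$ is solvable. The type attains a maximum on each compact set. So the inductive hypothesis and Lemma 2.1(a) solve all problems whose points have type less than $\tau$.

Let $F\subset X$ be the set of points of type $\tau$. It is closed in the open set of points of type at most $\tau$. Fix compact invariant sets $C\subset O$ and $C_\alpha\subset C\cap O_\alpha$. By Lemma 2.1(a), it suffices to find an identification near $C$ that preserves each $R_\alpha$ near $C_\alpha$. Choose invariant open sets
$$C_\alpha\subset O_\alpha''\Subset O_\alpha'\Subset O_\alpha .$$

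**Step 1: completing the constraints along $F$.** By Lemma 4.1, the spaces $\mathsf T_x$ form a Euclidean $G$-vector bundle over $F$, and $\operatorname{ver}_x$ is continuous there. We seek a continuous equivariant field $\sigma(\lambda,x):\mathsf T_x\to\mathcal F$ on $O\cap(\Lambda\times F)$, locally with values in a finite-dimensional space, such that
$$\operatorname{ver}_x\sigma=\mathrm{id},\qquad\|\sigma\|<1,\qquad\sigma\operatorname{ver}_x=\mathrm{id}\ \text{ on }W_\alpha(\lambda,x)\ \text{ if }(\lambda,x)\in O_\alpha' .$$
These conditions are convex. By an invariant partition of unity, it suffices to satisfy them near one orbit.

Take the largest $\alpha$ for which $\overline{O_\alpha'}$ contains that orbit, and put $W=W_\alpha(\lambda,x)$. If there is no such $\alpha$, put $W=0$. Lemma 4.2(b) gives a complete subspace of small slope at a point of the orbit. Extend it equivariantly using a slice, obtaining a field $W^0$ that is complete at nearby points of $F$.

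Let $\sigma$ equal $\sigma_W$ on $\operatorname{ver}_xW$, and $\sigma_{W^0}$ on the orthogonal complement. Then
$$\|\sigma\|\le\|\sigma_W\|+\|\sigma_{W^0}\|<1$$
near the orbit, by Lemma 4.2(c). The third condition follows from nesting.

Thus $\hat W=\sigma(\mathsf T_x)$ is complete, has slope less than $1$, and contains $W_\alpha$ on $O_\alpha'$.

**Step 2: a new constraint.** The space $X/G$ is compact and finite-dimensional, so there is an embedding $\iota:X/G\to\mathbb R^e$. The subspace $F/G$ is locally compact.

It is also locally contractible. Indeed, apply Proposition 5.1(a) to $X\to\mathrm{pt}$ at $x\in F$. The core is $\mathbb R^k\times G/G_x$, and stabilizers are constant along the open cone rays. So $(U\cap F)/G$ contracts first to the image of the core and then to a point.

By Borsuk's theorem, a locally compact, locally contractible subset of $\mathbb R^e$ is a neighborhood retract. Let $\pi$ retract an open neighborhood of $\iota(F/G)$ onto $F/G$. Put
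$$B=\{(\lambda,v,y):y\in F,\ Gy=\pi(v),\ (\lambda,y)\in O\}.$$
For $b=(\lambda,v,y)$, set $c(b)=y$ and $W_b=\hat W(\lambda,y)$.

Let $\Gamma$ be as in Lemma 6.1, and let $\Gamma_F$ be its compact part over $F$. Lemmas 4.3 and 4.2(c) give a constraint $R_*$ on a small invariant neighborhood $O_*$ of $\Gamma_F$ in $\Lambda\times\mathbb R^e\times X$.

Append it to the old constraints, restricted to $O_\alpha''\times\mathbb R^e$. We claim that the list is nested if $O_*$ is small. Suppose $R_*(\lambda,v,z)=(\lambda,v,y)$ near a point of an overlap. Then $y$ is close to $z$, so $(\lambda,y)\in O_\alpha'$. Hence $u_\rho(z)=u_\rho(y)$ for all $\rho\in W_\alpha(\lambda,y)$. Local uniqueness in (6) gives
$$R_\alpha(\lambda,z)=R_\alpha(\lambda,y).$$
Both nesting conditions follow.

**Step 3: solving.** Restrict this new problem on $O\times\mathbb R^e$ to the points with $x\notin F$. It has a solution by induction.

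At a point of $O_*$ with $x\in F$, the group $G_x$ is contained in the stabilizer of its image under $R_*$. The two groups have the same type, so they are equal. Proposition 5.2 therefore extends the solution over $O_*$, preserving $R_*$. By nesting, it also preserves the old constraints there.

We now have a solution near $\Gamma$. Forget $R_*$, and apply Lemma 6.1 to the problem with constraint domains $O_\alpha''$. This gives the required identification near $C$. ∎

**Proof of Theorem A.** Take $\Lambda$ to be a point, $O=X$, and no constraints. By compactness, the terms of a solution are eventually $G_i$-homeomorphisms from all of $X$ onto all of $X_i$. Their displacement in $\mathcal X$ tends to zero. Their inverses are the required $h_i$. ∎

**Proof of Corollary B.** The class $\mathcal A$ is compact [BGP]. If $Y_i\to X$ in $\mathcal A$, then $(Y_i,\operatorname{Isom}Y_i)$ subconverges to some $(X,G)$ [FY1, Proposition 3.6]. By Theorem A, every $X\in\mathcal A$ therefore has a neighborhood whose members admit the required homeomorphism onto $X$. Take a finite subcover. ∎

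**Proof of Corollary C.** Otherwise there are pairs $(Y_i,\Gamma_i)$ for which the assertion fails with $N=i$. Pass to a limit $(X,G)$, and use Theorem A to regard $\Gamma_i$ as a subgroup of $G$ acting on $X$.

By Jordan's theorem, the $\Gamma_i$ have abelian subgroups of bounded index. These subconverge to a closed abelian subgroup of finite index in $G$. So the identity component $T$ of $G$ is a torus. It is normalized by $\Gamma_i$, and $[\Gamma_i:\Gamma_i\cap T]\le[G:T]$. This is a contradiction for large $i$. ∎
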